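\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\La}{\Lambda}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Cov}{\operatorname{Cov}}

\begin{document}
\title[On the critical point of planar rigidity percolation]{On scale invariance, exponents and universality of rigidity percolation in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Keep each bar of a generic triangular lattice with probability $p$. What does the network look like at the threshold $p_r$ for an infinite rigid cluster? We prove that it is critical at every scale: a rigid cluster crosses a rectangle with probability bounded away from $0$ and $1$, uniformly in the size of the rectangle and in the boundary conditions. We also prove that this critical point differs from that of ordinary percolation: rigid clusters do not converge to the scaling limit of Bernoulli clusters. Near $p_r$ we obtain two-sided power-law bounds for the order parameter and the correlation length, with the strict inequality $\nu>1$, and we show that the density of floppy modes has a H\"older continuous second derivative. These are qualitative features of the picture found numerically by Jacobs and Thorpe.
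\end{abstract}

\section{Introduction}

Place joints in general position in the plane, connect them by bars following the pattern of the triangular lattice, and keep each bar independently with probability $p$. By Laman's theorem \cite{Laman}, the parts of this network that cannot be deformed depend only on the graph of the remaining bars. One of these parts is infinite when $p$ exceeds a threshold $p_r$. This is \emph{generic rigidity percolation}, a basic model for the onset of stiffness in glasses and gels.

On random graphs the transition is well understood. Kasiviswanathan, Moore and Theran \cite{KMT} showed that a giant rigid component appears abruptly. Barr\'e, Lelarge and Mitsche \cite{BLM} used sliders to interpolate between rigidity and connectivity, and found a tricritical point between the two regimes. Peled \cite{Peled} recently computed the rank of the rigidity matrix in every dimension. On the lattice, the questions behind these works remain: Is the threshold a scale-invariant critical point? If so, is it the critical point of ordinary percolation?

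Simulations suggest that the answers are yes and no. Jacobs and Thorpe \cite{JT} found $p_r\simeq0.6602$, exponents $\nu\simeq1.21$ and $\beta\simeq0.18$, and a cusp in the second derivative of the number of floppy modes. Ordinary percolation has $\nu=4/3$ and $\beta=5/36$. The interpretation of such data was debated \cite{MDL}, and numerical work continues \cite{JB,Lu}. On the rigorous side, Holroyd \cite{H98} proved that $p_r$ lies strictly between the connectivity threshold and $1$, and H\"aggstr\"om \cite{Hag} proved that the infinite rigid component is unique. Holroyd \cite{H01} showed that free and wired boundary conditions give the same clusters for $p\ne p_r$, and left the critical case open. The main obstacle is that rigidity is not local: one bar can freeze a mechanism that extends far away.

We obtain the following results:
\begin{itemize}
\item We prove crossing estimates at $p_r$, at all scales and for all boundary conditions.
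\item We show that rigid clusters do not have the scaling limit of Bernoulli percolation.
\item We prove power-law bounds at and near $p_r$. In terms of exponents they read $0<\beta<\infty$ and $1<\nu<\infty$.
\item We show that the density of floppy modes is twice differentiable through $p_r$, with a H\"older second derivative. In terms of exponents, $\alpha<0$.
\end{itemize}

To prove the crossing estimates, we view the rank of the rigidity matrix as a ground state energy and the missing bars as quenched disorder. We then play bulk fluctuations against a surface term, following Imry and Ma \cite{IM} and Aizenman and Wehr \cite{AW}. Bounding the surface term along rings is borrowed from work on the random field Ising model \cite{AP,DX}. The new difficulty is that boundary conditions act through isolated joints, separated by rigid or empty regions of all sizes. The strict inequality $\nu>1$ improves on the general bound $\nu\ge1$ of \cite{CCFS}; it uses the decision tree argument of O'Donnell and Servedio \cite{OS}, see also \cite{SS}. The comparison with ordinary percolation rests on the fact that two rigid clusters share at most one joint, which we exploit as in the counting proof of the five-arm exponent (see \cite{Nolin}).

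Section~\ref{sec:defs} contains the definitions and results, and Section~\ref{sec:det} the deterministic lemmas. We define the correlation length in Section~\ref{sec:length}, and construct rigid clusters at all smaller scales in Section~\ref{sec:bodies}. The theorems are proved in Sections~\ref{sec:cross}--\ref{sec:univ}, and a general percolation lemma in Section~\ref{sec:rsw}.

\section{Definitions and statements of results}\label{sec:defs}

Let $\T$ be the triangular lattice, drawn as usual with edges of length one. Distances and diameters refer to the norm that extends the graph distance. We write $\La_n(x)$ for the closed hexagon of radius $n$ around a vertex $x$, $\La_n=\La_n(0)$, and $\partial\La$ for the boundary cycle of a hexagon $\La$. A configuration $\omega$ is a set of edges, called open, and $\omega_\La$ is the graph of open edges in $\La$. Under $\PP=\PP_p$ the edges are open independently with probability $p$.

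The drawing serves only for topology. For the mechanics, each vertex $v$ has a position $\mathbf x(v)\in\mathbb R^2$, and all coordinates are algebraically independent.

\begin{definition}
A \textbf{motion} of a graph is a map $\mu$ from its vertices to $\mathbb R^2$ with $\langle\mu(u)-\mu(v),\mathbf x(u)-\mathbf x(v)\rangle=0$ for each edge $uv$. It is \textbf{trivial} on a set $S$ if it agrees on $S$ with an infinitesimal isometry of the plane. A finite graph is \textbf{rigid} if all its motions are trivial. Two edges of a graph are in the same \textbf{rigid component} if some finite rigid subgraph contains both.
\end{definition}

The matrix of these equations is the rigidity matrix, and $\rk$ denotes its rank. Let $\theta(p)$ be the probability that the origin belongs to an infinite rigid component, and $p_r=\inf\{p:\theta(p)>0\}$. By \cite{H98}, $0<p_r<1$.

\begin{definition}
Let $\Omega$ be a compact region bounded by finitely many disjoint simple polygons, and let $A,B$ be disjoint finite unions of segments of its boundary. The \textbf{crossing event} $\cR_n(\Omega,A,B)$ occurs if a single rigid component of $\omega$ contains a curve joining $nA$ to $nB$ inside $n\Omega$.
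\end{definition}

This event depends on edges far from $n\Omega$. Our first theorem holds whatever their state.

\begin{theorem}\label{th:cross}
Let $\Omega$ be a rectangle with opposite sides $A,B$, and let $\delta>0$. There is $c>0$ such that, for all large $n$ and every configuration $\xi$ outside the $\delta n$-neighbourhood of $n\Omega$,
\[
c\le\PP_{p_r}\big(\cR_n(\Omega,A,B)\mid\xi\big)\le1-c .
\]
\end{theorem}

Critical Bernoulli percolation satisfies the same bounds, but the two models can be told apart on large scales. Let $\mathcal B_n(\Omega,A,B)$ be the event that an open cluster of critical site percolation on $\T$ contains a curve joining $nA$ to $nB$ inside $n\Omega$.

\begin{theorem}\label{th:univ}
There are finitely many triples $(\Omega_i,A_i,B_i)$ such that the total variation distance between the joint law of the events $\cR_n(\Omega_i,A_i,B_i)$ at $p_r$ and the joint law of the events $\mathcal B_n(\Omega_i,A_i,B_i)$ does not tend to $0$ as $n\to\infty$.
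\end{theorem}

We turn to the power laws. Let $\rho^+_p(n)$ be the probability that $\omega_{\La_{4n}}$ has a rigid subgraph of diameter at least $n$.

\begin{theorem}\label{th:power}
There are $c,C>0$ such that the following hold for $n\ge2$ and for $p\ne p_r$ in a neighbourhood of $p_r$.
\begin{itemize}
\item[(a)] At $p_r$, the origin belongs to a rigid component of diameter at least $n$ with probability between $cn^{-2}$ and $Cn^{-c}$.
\item[(b)] There is a correlation length $L(p)$ such that $c\le\rho_p^+(n)\le1-c$ for $n<L(p)$, and $|\rho_p^+(n)-\one_{p>p_r}|\le Ce^{-cn/L(p)}$ for all $n$. It satisfies
\[
c|p-p_r|^{-1-c}\le L(p)\le C|p-p_r|^{-C}.
\]
\item[(c)] If $p>p_r$, then $c(p-p_r)^C\le\theta(p)\le C(p-p_r)^c$.
\end{itemize}
\end{theorem}

The role of the free energy is played by the density of floppy modes,
\[
f(p)=\lim_{n\to\infty}|\La_n|^{-1}\,\EE_p\big[2|\La_n|-\rk\omega_{\La_n}\big],
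\]
where $|\La_n|$ is the number of vertices.

\begin{theorem}\label{th:smooth}
The function $f$ is twice differentiable on $(0,1)$, and $f''$ is locally H\"older continuous.
\end{theorem}

\begin{remark}
We do not prove that the exponents or the scaling limit exist. Theorem~\ref{th:univ} concerns the geometry of the clusters; it does not by itself give $\nu\ne4/3$, and it leaves open a coincidence along a subsequence of scales.
\end{remark}

We shall need a Russo--Seymour--Welsh lemma for dependent percolation. K\"ohler-Schindler and Tassion \cite{KST} proved such a statement on the square lattice, and remark that their proof extends to other symmetric lattices. We give a complete proof of the version that we use. Let $B(x,r)$ be the closed Euclidean disc. Let $\mathcal A(n)$ be the event that an open path leads from $B(0,n)$ to the complement of $B(0,100n)$, and $\mathcal C(R)$ the event that an open cycle in $B(0,3R)\setminus B(0,R)$ surrounds the origin.

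\begin{lemma}\label{lem:rsw}
There is $C_0$ such that for each $a>0$ there is $a'>0$ with the following property. Consider a positively associated bond percolation on the triangular or hexagonal lattice, invariant under translations and under rotation by $2\pi/3$ about a vertex $0$. If $n\ge1$ and $\PP(\mathcal A(n))\ge a$, then $\PP(\mathcal C(R))\ge(a')^{R/n}$ for all $R\ge C_0n$.
\end{lemma}

\section{Properties of (deterministic) configurations}\label{sec:det}

A set of vertices is \emph{locked} in a finite graph if every motion is trivial on it. A graph is \emph{independent} if the rows of its rigidity matrix are. A \emph{stress} is a choice of coefficients for the rows. It is in equilibrium at $v$ if the resulting combination vanishes in the columns of $v$, and it is a \emph{self-stress} if it is in equilibrium everywhere. We use the following standard facts about the plane, see \cite{GSS}.
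\begin{itemize}
\item[(R1)] The union of two rigid graphs with two common vertices is rigid. A rigid graph with at least three vertices is $2$-connected.
\item[(R2)] A set of at least two vertices is locked if and only if it lies in one rigid component.
\item[(R3)] Minimal dependent graphs are rigid. Hence the restriction of a self-stress to a rigid component is a self-stress.
\end{itemize}

Fix a hexagon $\La$. A vertex of $\La$ is \emph{pinned} if every motion of $\omega_\La$ that vanishes on $\partial\La$ vanishes at this vertex. Let $W_\La$ be the subgraph of $\omega_\La$ induced by the pinned vertices. A pair of pinned vertices is \emph{active} in $\La$ if it is not locked in $\omega_\La$. For $S\subseteq\La$, restrict the motions of $\omega_\La$ to the pinned vertices of $S$, and let $D(S,\La)$ be the dimension of the resulting space modulo trivial motions. Finally let
\[
G_\La(\omega)=\rk\omega_\La-\rk^\partial\omega_\La ,
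\]
where $\rk^\partial$ is the rank after deleting the columns of $\partial\La$. Thus $G_\La$ is the dimension of the space of \emph{$\La$-stresses}, those in equilibrium off $\partial\La$, modulo self-stresses. These definitions also apply when $\omega$ has edges that are not lattice edges.

\begin{lemma}\label{lem:pin}
\begin{itemize}
\item[(a)] If $S\subseteq\La'\subseteq\La$, then $W_\La\cap\La'\subseteq W_{\La'}$ and $D(S,\La)\le D(S,\La')$.
\item[(b)] Let $v$ be pinned, and let $S$ meet every path of $W_\La$ from $v$ to $\partial\La$. Then every motion of $\omega_\La$ that vanishes on $S$ vanishes at $v$.
\item[(c)] Adding an edge $uv$ raises $G_\La$ by one if the pair $uv$ is active, and leaves it unchanged otherwise. In particular $G_\La$ is increasing.
\end{itemize}
\end{lemma}
\begin{proof}
For (a), extend by zero a motion that vanishes on $\partial\La'$.

Let $H$ be the complete graph on $\partial\La$. By (R2), $W_\La\cup H$ is a rigid component of $\omega_\La\cup H$. For (b), keep the motion on the connected component of $v$ in $W_\La-S$ and set it to zero elsewhere. This gives a motion of $W_\La\cup H$ that vanishes on $\partial\La$, hence everywhere.

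For (c), note that $\rk^\partial\omega_\La=\rk(\omega_\La\cup H)-\rk H$. So the increment is one if $uv$ is locked in $\omega_\La\cup H$ but not in $\omega_\La$, and zero otherwise. In the first case the rigid component containing $u,v$ uses an edge of $H$, so $u$ and $v$ are pinned. Conversely, a pinned pair is locked in $\omega_\La\cup H$.
\end{proof}

For $\La'\subset\La$, let $T(\La',\La)$ be the value of $G_\La$ when all edges of $\La'$ are open, minus its value when they are all closed. This is our surface term.

\begin{lemma}\label{lem:ring}
Let $S_1,\dots,S_k$ cover a cycle of $\T$ that surrounds $\La'$. Let $\La^i$ be hexagons with $S_i\subseteq\La^i\subseteq\La\setminus\La'$. Then $T(\La',\La)\le\sum_i(D(S_i,\La^i)+3)$.
\end{lemma}
\begin{proof}
Let $S$ be the vertex set of $\bigcup_i(S_i\cap W_{\La^i})$; it does not depend on the edges of $\La'$. The restrictions to $S$ of the motions of $\omega_\La$ form a space whose dimension is at most the right-hand side. Open the edges of $\La'$ one by one. When $G_\La$ increases, the ends of the new edge are pinned. By Lemma~\ref{lem:pin}(a,b), the values of a motion at these ends are determined by its restriction to $S$. Some motion violates the equation of the new edge, so the dimension drops.
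\end{proof}

We now define two kinds of local objects. Both are finite unions of closed triangles of $\T$, and both \emph{carry} certain edges of the dual hexagonal lattice.

\begin{definition}
A \textbf{body} is the closed disc bounded by the outer cycle of a finite rigid subgraph of $\omega$ with at least three vertices. It carries all dual edges between its triangles.

Let $U$ be a finite union of triangles. An edge between two of them is \textbf{loose} if it is closed, or if a motion of $\omega$ supported on the interior vertices of $U$ is nonzero at one of its ends. We call $U$ a \textbf{hole} if its triangles are connected through loose edges. It then carries the duals of its loose edges.
\end{definition}

An \emph{object} is a body (sign $+$) or a hole (sign $-$). Being a body is an increasing property of the edges in $U$, and being a hole is a decreasing property of the edges between triangles of $U$. The \emph{faces} of $\La$ are the classes of its triangles connected through edges not in $W_\La$.

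\begin{lemma}\label{lem:obj}
\begin{itemize}
\item[(a)] Take a family of bodies of bounded diameter whose interiors have a connected union. The rigid graphs of its inclusion-wise maximal members have their union in one rigid component, and this union is rigid if it is finite.
\item[(b)] Every face of $\La$ is a hole.
\item[(c)] Suppose that $\La$ contains no object of diameter at least $s\ge2$, and that $\La'\subseteq\La$ contains the $s$-neighbourhood of a lattice edge. If this edge is active in $\La'$, it is active in $\La$.
\end{itemize}
\end{lemma}
\begin{proof}
If two discs have overlapping interiors and are not nested, their boundaries share two points. So (a) follows from (R1).

Let $v$ be an unpinned vertex of a face $U$. All unpinned vertices of $U$ are interior to $U$. Take a motion that vanishes on $\partial\La$ but not at $v$, and set it to zero outside $U$. The result is a motion supported on the interior of $U$, which proves (b).

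For (c), an end of the edge that is unpinned in $\La$ is moved by a motion supported in its face, hence is unpinned in $\La'$. If the ends are locked in $\omega_\La$, their rigid component lies in $\La'$.
\end{proof}

\begin{definition}
An \textbf{$m$-barrier} of a given sign at $x$ is a dual cycle around $\La_m(x)$, each edge of which is carried by an object of this sign contained in $\La_{5m}(x)\setminus\La_m(x)$.
\end{definition}

\begin{lemma}\label{lem:screen}
Suppose that $\omega$ has an $m$-barrier at $x$, and that $\La_{5m}(x)\subseteq\La$.
\begin{itemize}
\item[(a)] If the sign is $+$, then for every $\omega'\subseteq\omega$ the difference $G_\La(\omega)-G_\La(\omega')$ is at least $D(\La_m(x),\La)$, evaluated in $\omega'$.
\item[(b)] If the sign is $-$, then $\La_m(x)$ meets neither $W_\La$ nor any rigid subgraph of $\omega$ of diameter larger than $10m$.
\item[(c)] For either sign, no pair in $\La_m(x)$ is active, and $G_\La$ does not depend on the edges of $\La_m(x)$.
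\end{itemize}
\end{lemma}
\begin{proof}
For sign $+$, Lemma~\ref{lem:obj}(a) gives a locked cycle around $\La_m(x)$. By Lemma~\ref{lem:pin}(b), the pinned vertices of $\La_m(x)$ form a locked set. Let $H$ be the complete graph on those that are already pinned in $\omega'$. Then
\[
G_\La(\omega)=G_\La(\omega\cup H)\ge G_\La(\omega'\cup H)=G_\La(\omega')+\rk(\omega'_\La\cup H)-\rk\omega'_\La,
\]
which is (a).

For sign $-$, a motion supported in the interior of $\La_{5m}(x)$ vanishes on $W_\La$. It also vanishes on a rigid subgraph of diameter larger than $10m$, being trivial on it and zero at two of its vertices. So these graphs have no loose edge and cannot cross the barrier. This gives (b), because every pinned vertex is connected to $\partial\La$ in $W_\La$, by Lemma~\ref{lem:pin}(b) with $S=\emptyset$.

Part (c) follows from Lemma~\ref{lem:pin}(c), since the barrier does not depend on the edges of $\La_m(x)$.
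\end{proof}

\section{The correlation length}\label{sec:length}

From now on $p$ ranges over a fixed compact subinterval of $(0,1)$ with $p_r$ in its interior, and constants are uniform in $p$. We use freely the Harris and BK inequalities, Russo's formula and the Peierls argument for finite-range dependent percolation \cite{Grimmett}. By the Harris inequality and Strassen's theorem, conditioning on an increasing (decreasing) event can be realized by opening (closing) some of the edges on which the event depends.

Let $\cO^\pm(n,R)$ be the event that $\La_R$ contains an object of sign $\pm$ and diameter at least $n$. Put $\rho^\pm(n)=\PP(\cO^\pm(n,4n))$; this agrees with Section~\ref{sec:defs}. Let $b^\pm(m)$ be the probability of an $m$-barrier of sign $\pm$ at a given vertex.

\begin{lemma}\label{lem:PP}
For all $a,M>0$ there are $a',M'>0$ such that $\PP(\cO^\pm(n,Mn))\ge a$ implies $b^\pm(m)\ge(a')^{m/n}$ for all $m\ge M'n$.
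\end{lemma}
\begin{proof}
For $n<1000$, prescribe the state of $O(m)$ edges. Otherwise let $\Pi$ be the set of dual edges carried by objects of the given sign and diameter at most $2Mn$. It is a monotone and symmetric function of $\omega$. By a union bound, $\Pi$ satisfies $\mathcal A(n/1000)$ with probability at least $a/(CM^2)$. Apply Lemma~\ref{lem:rsw} with $R=6m/5$.
\end{proof}

\begin{lemma}\label{lem:HP}
There is $\varepsilon_1>0$ such that, if $n\ge2$ and $\rho^\pm(n)>1-\varepsilon_1$, then $b^\pm(R)\ge1-Ce^{-cR/n}$ for all $R$. Moreover $\theta(p)\ge cn^{-2}$ if the sign is $+$, and $\theta(p)=0$ if it is $-$.
\end{lemma}
\begin{proof}
Taking $\varepsilon_1$ small forces $n$ to be large. Let $m=100n$, and define $\Pi$ as above with $M=4$. Suppose that $b^\pm(m)\le1-\varepsilon_0$. Then the planar dual of $\Pi$ crosses $\La_{4m}\setminus\La_{2m}$ with probability at least $\varepsilon_0$. By a union bound and Lemma~\ref{lem:rsw}, it satisfies $\mathcal C(n/100)$ with probability at least some $c(\varepsilon_0)>0$. Boundedly many translates of this event exclude $\cO^\pm(n,4n)$, which is a contradiction if $\varepsilon_1$ is small.

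So $b^\pm(m)>1-\varepsilon_0$. Call $x\in m\T$ good if it has an $m$-barrier. For small $\varepsilon_0$, the Peierls argument gives a circuit of good sites in $\La_{3R}\setminus\La_{2R}$, except with probability $Ce^{-cR/n}$. The outer boundary of the union of the discs enclosed by their barriers is an $R$-barrier. With probability at least $1/2$ there is also an infinite good path from $0$. For sign $+$, Lemma~\ref{lem:obj}(a) then gives an infinite rigid component that meets $\La_{10m}$. For sign $-$, use Lemma~\ref{lem:screen}(b).
\end{proof}

We define
\[
L=L(p)=\inf\{n\ge2:\ \max(\rho^+(n),\rho^-(n))>1-\varepsilon_1\}.
\]
The hypothesis of Lemma~\ref{lem:HP} is open in $p$, so $L(p_r)=\infty$. By monotonicity, only the sign $+$ matters above $p_r$, only the sign $-$ matters below, and $L$ increases as $p$ approaches $p_r$ from either side.

An object of diameter in $[s,2s)$ inside $\La_R$ lies in one of $C(R/s)^2$ translates of $\La_{4s}$. The Harris inequality, applied over $s=n,2n,4n,\dots$, gives
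\begin{equation}\label{eq:none}
1-\PP(\cO^\pm(n,R))\ge e^{-C(R/n)^2}\qquad\text{for }2\le n\le R<L/2 .
\end{equation}

\section{Bodies at all scales}\label{sec:bodies}

The goal of this section is the following.

\begin{proposition}\label{prop:bodies}
There is $c>0$ such that $b^+(m)\ge c$ for all $m\le L$.
\end{proposition}

We first show that holes cannot be common where bodies are rare. We then show that the two kinds of objects cannot both be rare. In each case, the contrary would let us raise $G_\La$ by an amount proportional to the area of $\La$, whereas a ring bounds the increase by a multiple of the perimeter.

\begin{lemma}\label{lem:either}
For all $a,M>0$ there are $a',M'>0$ such that, if $M'n<L$ and $\PP(\cO^+(n,Mn)\cup\cO^-(n,Mn))\ge a$, then $b^+(m)\ge(a')^{m/n}$ for all $m\ge M'n$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:PP} we may assume that $b^-(3r)\ge a_1>0$, where $r\ge2$ is a bounded multiple of $n$. We shall choose constants $k\ge15$, $K\ge10k$, $\varepsilon$ and $a_2$, in this order. Put $\La=\La_{3Kr}$. By Lemma~\ref{lem:PP} again, it suffices to rule out $\PP(\cO^+(r,3Kr))<a_2$, so assume this inequality.

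For $x\in r\T$ write $\La^x=\La_{3kr}(x)$. Given an independent $I\subseteq\omega_{\La^x}$, restrict the $\La^x$-stresses supported on $I$ to the edges of $\La_r(x)$. Let $Y_x$ be the largest dimension obtained in this way; it is an increasing function of $\omega$. Let $\lambda$ be the least integer with $\PP(Y_x>\lambda)\le\varepsilon$, so that $\PP(Y_x\ge\lambda)>\varepsilon$.

Call $x$ \emph{inner} if $x\in\La_{Kr}$. Let $\omega^+\supseteq\omega$ have the law of $\omega$ conditioned on $Y_x\ge\lambda$ for all inner $x$, and agree with $\omega$ outside $\La'=\La_{(K+3k)r}$. The density of this law is at most $\varepsilon^{-CK^2}$. Consider the following events.
\begin{itemize}
\item[(i)] In $\omega$, $\La$ contains no hole of diameter at least $kr$.
\item[(ii)] In $\omega$, more than $12K$ inner sites with disjoint $\La^x$ have a $3r$-barrier of sign $-$.
\item[(iii)] We have $Y_x\le\lambda$ for the $12K$ sites $x\in r\T\cap\partial\La_{2Kr}$.
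\item[(iv)] In $\omega^+$, $\La$ contains no body of diameter at least $r$.
\end{itemize}
By \eqref{eq:none}, (i) has probability at least $\delta=e^{-C(K/k)^2}$. By Chernoff's bound, at least $ca_1K^2$ inner sites have a barrier, except with probability $e^{-ca_1K^2}$. This is below $\delta/4$ if $k$ is large. A fraction $c/k^2$ of these sites have disjoint $\La^x$, which gives (ii) if $K$ is large. Event (iii) fails with probability at most $12K\varepsilon$, and (iv) with probability at most $a_2\varepsilon^{-CK^2}$. Choosing $\varepsilon$ and then $a_2$ small, we can fix an outcome where all four hold.

\emph{Upper bound.} Let $I$ be an independent graph on the vertices of $\La$, whose edges outside $\La'$ are in $\omega$. Suppose that a $\La$-stress on $I$ vanishes on the hexagons $\La_r(x)$ of the sites in (iii). Its part inside this ring is then a self-stress, hence zero. Therefore
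\begin{equation}\label{eq:cap}
\dim\{\text{restrictions to $\La'$ of $\La$-stresses on }I\}\le12K\lambda .
\end{equation}
Take a maximal independent subgraph $I_0$ of $\omega_\La$, and extend it to one, $I$, of $\omega^+_\La$. The spaces of $\La$-stresses on $I_0$ and $I$ have dimensions $G_\La(\omega)$ and $G_\La(\omega^+)$. As $I\setminus I_0\subseteq\La'$, we get $G_\La(\omega^+)-G_\La(\omega)\le12K\lambda$.

Moreover $\lambda\ge1$. Indeed, by (i) every lattice segment of length $kr$ in $\La'$ contains a pinned vertex. Take two pinned vertices $u,v\in\La'$ at distance at least $r$. The pair is active by (iv), so $I_0\cup\{uv\}$ is independent and has a $\La$-stress that is nonzero on $uv$. Now apply \eqref{eq:cap}.

\emph{Lower bound.} Let $x$ be one of the sites in (ii), and $B=\La_{3r}(x)$. We claim that
\begin{equation}\label{eq:gain}
G_{\La^x}(\omega^+)-G_{\La^x}(\omega^+\setminus B)\ge\lambda .
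\end{equation}
The left side is the dimension of the space of $\La^x$-stresses of $\omega^+$, modulo those that agree on $B$ with a self-stress of $\omega^+_{\La^x}$. Suppose that such a stress is supported on an independent graph. By (iv), each rigid component with an edge in $\La_r(x)$ lies in $B$. By (R3) the stress restricts to a self-stress of this component, so it vanishes there. Hence the left side of \eqref{eq:gain} is at least $Y_x(\omega^+)\ge\lambda$.

Go from $\omega$ to $\omega^+$ one edge at a time, leaving for last the edges in the hexagons $\La_{15r}(x)$ of the sites in (ii). Before these last edges are added, the barrier at $x$ is still present. By Lemma~\ref{lem:screen}(c), $G_{\La^x}$ is then at most $G_{\La^x}(\omega^+\setminus B)$. So the edges of $\La_{15r}(x)$ raise $G_{\La^x}$ at least $\lambda$ times. By (i), (iv) and Lemma~\ref{lem:obj}(c), each of these steps also raises $G_\La$. Thus $G_\La(\omega^+)-G_\La(\omega)>12K\lambda$, a contradiction.
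\end{proof}

Lemma~\ref{lem:ring} loses a constant for each piece of the ring. The next lemma removes this loss over any range of scales in which objects are rare, however long that range is.

\begin{lemma}\label{lem:line}
There is an absolute constant $\rho_0\in(0,1)$ with the following property. Let $16\le r\le n$ be powers of two, and suppose that $\rho^\pm(s)\le\rho_0$ for all powers of two $s\in[r/8,n]$. Put $\La=\La_{9n}$ and $X=D(\La_n,\La)+3$. Let $\cE$ be an event of probability at least $1/2$ on which $\La$ contains no object of diameter at least $n$. For $z\in\La_{2n}$, cut $\partial\La_{4n}(z)$ into segments $I$ of length $r$. Then, for all $t\ge1$,
\[
\EE[\min(X,t)\one_\cE]\le19\sum_I\EE[\min(D(I,\La),t)\one_\cE].
\]
\end{lemma}
\begin{proof}
Call the segments $I$ \emph{units}. Divide each side of the hexagon dyadically, so that segments of level $j$ have length $2^jr$, for $0\le j\le h$ with $2^hr=4n$. A \emph{cluster} is a rigid component of $\omega_\La$ or a face of $\La$. It has level $j$ if its diameter is in $[2^jr/8,2^jr/4)$. A component meets a unit if they share a vertex, and a face does so if they share an unpinned vertex.

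Let $N(J)$ be the number of clusters of level $j$ that meet a segment $J$ of level $j$. Each of them witnesses one of boundedly many translates of $\cO^\pm(s,4s)$, with $s=2^jr/8$. Distinct clusters of the same sign give disjoint witnesses. By the BK inequality, $N(J)$ is bounded by a variable of $L^2$ norm at most $C\sqrt{\rho_0}$, which depends only on the edges within distance $2^jr$ of $J$.

\emph{A walk.} On $\cE$, walk along each side from its first unit to its last, as follows. Suppose that a cluster of some level $j$ meets the current unit and also a later unit of the same segment of level $j$. Then choose such a cluster, and \emph{jump} to the last unit of this segment that it meets. Otherwise move to the next unit. Let $V$ be the total number of visited units.

Connect the visited units through the clusters used in the jumps; inside a face, use a curve that avoids $W_\La$. As these clusters have diameter less than $n$, we obtain a closed curve in $\La$ that winds around $\La_n$. It meets $W_\La$ only in the visited units and in the rigid components used. Lemma~\ref{lem:pin}(b) gives
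\begin{equation}\label{eq:walk}
X\le\sum_ID(I,\La)+9V .
\end{equation}
Call a unit \emph{clear} if it meets no cluster of diameter at least $r/8$. A clear unit has a pinned vertex in its first and in its last quarter, and these form an active pair. So $D(I,\La)\ge1$ when $I$ is clear. In view of \eqref{eq:walk}, it suffices to prove that, in expectation on $\cE$, at least half of the visited units of each side are clear.

\emph{Decoupling.} Fix a side. Call a segment \emph{alive} if $\cE$ holds and it contains a visited unit. Let $a_j$ and $d_j$ be the averages of $\PP(J\text{ alive})$ and of $\EE[N(J)\one_{J\text{ alive}}]$ over the segments $J$ of level $j$. Note that $a_h\ge1/2$. Let $M_j$ be the supremum of the average of $\EE[g_J\one_{J\text{ alive}}]$, over all families $g_J\ge0$ with $\|g_J\|_2\le1$ such that $g_J$ depends on the edges within distance $2^jr$ of $J$. Then $M_j\le1$ and $d_j\le C\sqrt{\rho_0}M_j$.

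Let $g$ be the mean of the $g_J$ over the $128$ segments of level $j$ in a segment $J'$ of level $j+7$. Each $g_J$ is independent of all but six others, so $\|g-\EE g\|_2\le\sqrt{7/128}<1/4$. Also $g\le1+|g-\EE g|$, and $J'$ is alive whenever one of its subsegments is. Hence
\begin{equation}\label{eq:M}
M_j\le a_{j+7}+\tfrac14M_{j+7}\qquad(j\le h-7).
\end{equation}

Next, suppose that $J$ of level $j\ge1$ is alive but one of its halves is not. The jump over this half has an end in $J$, and takes place in an alive segment of some level $i\ge j$. Each cluster is used at most once in each segment of its level. Counting the ends of jumps, we get
\begin{equation}\label{eq:a}
a_j-a_{j-1}\le\sum_{i\ge j}2^{j-i}d_i .
\end{equation}

We prove by downward induction that $M_j\le4a_j$, and that $a_j\le2^{1/7}a_{j-1}$ if $j\ge1$. Assume both at all levels above $j$. If $j>h-7$, then $M_j\le2a_h\le4a_j$. Otherwise \eqref{eq:M} gives $M_j\le2a_{j+7}\le4a_j$. It follows that $d_i\le C\sqrt{\rho_0}\,2^{(i-j)/7}a_j$ for $i\ge j$. For small $\rho_0$, \eqref{eq:a} completes the induction.

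A visited unit that is not clear either starts a jump, or is the last unit met by some cluster in a segment of its level. The expected number of such units is at most $2\sum_j2^{h-j}d_j\le C\sqrt{\rho_0}\,2^ha_0$. The expected number of visited units is $2^ha_0$, so the lemma holds for small $\rho_0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:bodies}]
By Lemma~\ref{lem:either}, it suffices to find $a,M>0$ such that
\begin{equation}\label{eq:goal}
\PP(\cO^+(n,Mn)\cup\cO^-(n,Mn))\ge a
\end{equation}
for all powers of two $n$ with $Mn<L$. Let $s\le n$ be the largest power of two with $\max(\rho^+(s),\rho^-(s))>\rho_0$. It exists because a single triangle is a hole. By Lemma~\ref{lem:either}, there are a power of two $M_1\ge16$ and a constant $q>0$ such that $b^+(r)\ge q$ for $r=M_1s$. If $5r>n$, the same lemma gives \eqref{eq:goal}. So assume that $5r\le n$; Lemma~\ref{lem:line} then applies.

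We shall choose $\eta$, $K$ and $a$, in this order. Suppose that $\La_{3Kn}$ contains an object of diameter at least $n$ with probability less than $a$. Let $\La$ and $X$ be as in Lemma~\ref{lem:line}, and let $\lambda\ge3$ be the least integer with $\PP(X>\lambda)\le10^{-3}$. Write $G=G_\La$. Let $\xi$ be the configuration outside $\La_{7n}$, and $\bar G$ a conditional median of $G$ given $\xi$.

\emph{Step 1: $\PP(|G-\bar G|>\eta\lambda)\le\eta^2$.} Suppose that $G>\bar G+\eta\lambda$ with probability above $\eta^2/2$; the other case is symmetric. Draw $\omega^+_\La$ conditioned on this event. Keeping its $\xi$, draw $\omega^-_\La$ conditioned on $G\le\bar G$. Since $G$ is increasing, we can arrange that $\omega^-_\La\subseteq\omega^+_\La$. Both laws have density at most $4/\eta^2$.

Do this independently in $cK^2$ disjoint translates of $\La$ inside $\La_{Kn}$. Elsewhere let $\omega^-=\omega^+$, conditioned on the event that the translates of $X$ by the $12K$ sites of $n\T\cap\partial\La_{2Kn}$ are all at most $\lambda$. This event has probability at least $2^{-12K}$, by the Lov\'asz local lemma \cite{AS}.

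The densities of $\omega^\pm$ are bounded in terms of $\eta$ and $K$. If $a$ is small, there is thus an outcome in which neither configuration has an object of diameter at least $n$ in $\La_{3Kn}$. The same then holds for all configurations between them. By Lemma~\ref{lem:obj}(c), $G_{\La_{3Kn}}$ increases by at least $cK^2\eta\lambda$ from $\omega^-$ to $\omega^+$. By Lemma~\ref{lem:ring}, it increases by at most $12K\lambda$. This is a contradiction for large $K$.

\emph{Step 2: fluctuations.} Let $F$ be $G-\bar G$ truncated to $[-\lambda,\lambda]$. By Step 1, $\|F\|_2\le2\eta\lambda$. Let $\cE$ be the event that $|G-\bar G|\le\lambda/2$ and that $\La$ contains no object of diameter at least $n$. For small $\eta$ and $a$ it has probability at least $1-10^{-4}$.

For $x\in r\T\cap\La_{6n}$, let $A_x$ be the event of an $r$-barrier of sign $+$ at $x$. It does not depend on $\xi$. Couple $\omega$ with a larger configuration conditioned on $A_x$. Lemma~\ref{lem:screen}(a) gives
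\[
\Cov(F,\one_{A_x})\ge q\,\EE\big[\min(D(\La_r(x),\La),\lambda/2)\one_\cE\big].
\]
Put $N=n/r$. The sum of the $\one_{A_x}$ has variance at most $CN^2$, so these covariances add up to at most $C\eta\lambda N$.

Now apply Lemma~\ref{lem:line} with $t=\lambda/2$ and $z=irw$, for $0\le i<N$, where $w$ is the sum of two unit lattice vectors at angle $\pi/3$. Each unit lies in $\La_r(x)$ for one of its ends $x$, and each $x$ is used boundedly often. Since $\PP(X\ge\lambda)>10^{-3}$, the covariances add up to at least
\[
cqN\,\EE[\min(X,\lambda/2)\one_\cE]\ge cq\lambda N .
\]
This is a contradiction for small $\eta$, and \eqref{eq:goal} follows.
\end{proof}

\section{Proof of Theorem~\ref{th:cross}}\label{sec:cross}

It remains to produce holes. For this we first show that only boundedly many floppy modes feel a distant boundary.

Let each vertex own three of its edges, in a translation invariant way. A \emph{cell} of side $\ell$ consists of the edges owned by an $\ell\times\ell$ rhombus of vertices.

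\begin{lemma}\label{lem:algo}
Fix a sign and suppose that $b^\pm(m)\ge c$ for $m\le25^j\ell$. Let $Q$ be a cell of side $25^j\ell$. There is an algorithm that reads subcells of side $\ell$ one at a time, and reads on average a fraction at most $25^{-2\kappa j}$ of them, where $\kappa=\kappa(c)\in(0,1)$. It returns a configuration in $Q$ obtained from $\omega$ by successive changes, each confined to a hexagon $\La_m(x)$ that has, at that time, an $m$-barrier of this sign with $\La_{5m}(x)$ inside $Q$.
\end{lemma}
\begin{proof}
For $j=0$, read $Q$. For $j\ge1$, divide $Q$ into $625$ cells, and run the algorithm in all but the central one. Let $x$ be a vertex of the central cell, and $m=2\cdot25^{j-1}\ell$. If the output so far has an $m$-barrier at $x$, declare the central cell fully open (sign $+$) or fully closed (sign $-$), without reading it. Otherwise run the algorithm in it.

All changes favour barriers. So the central cell is skipped with probability at least $c$, independently of its content, and the fraction read is at most $(1-c/625)^j$.
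\end{proof}

Suppose that $F$ is determined by the cells read by an algorithm, and let $A_i$ be an event in the $i$-th cell. Unread cells are independent of $F$, and the sum below is a martingale in the order of reading. As in \cite{OS}, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:OS}
\sum_i\Cov(F,\one_{A_i})=\EE\Big[F\sum_{i\text{ read}}(\one_{A_i}-\PP(A_i))\Big]\le\|F\|_2\big(\EE\,\#\{i\text{ read}\}\big)^{1/2}.
\end{equation}

\begin{proposition}\label{prop:modes}
There are $c,\kappa,C>0$ such that $\EE D(\La_r,\La_n)\le C(r/n)^{1+\kappa}$ whenever $n\le L$ and $1\le r\le cn$.
\end{proposition}
\begin{proof}
Put $t(m)=\|T(\La_m,\La_{2m})\|_2$, and let $1000r\le m\le L$. Take a cell $Q$ inside $\La_m$ of side $25^j\cdot20r$, with $j$ maximal. Let
\[
F=G_{\La_{2m}}(\omega)-G_{\La_{2m}}(\omega\setminus\La_m),\qquad\text{so that}\quad0\le F\le T(\La_m,\La_{2m}).
\]
By Proposition~\ref{prop:bodies} and Lemma~\ref{lem:screen}(c), the algorithm with sign $+$ determines $F$ once the edges outside $Q$ are given.

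Let $A_i$ be the event of an $r$-barrier of sign $+$ at the centre of the $i$-th cell of side $20r$. By Lemmas~\ref{lem:screen}(a) and~\ref{lem:pin}(a), $\Cov(F,\one_{A_i})\ge c\,\EE D(\La_r,\La_{3m})$. There are at least $c(m/r)^2$ cells, so \eqref{eq:OS} gives
\begin{equation}\label{eq:D}
\EE D(\La_r,\La_{3m})\le C(r/m)^{1+\kappa}\,t(m).
\end{equation}

Apply Lemma~\ref{lem:ring} to $T(\La_{64m},\La_{128m})$ twice, with the cycles $\partial\La_{72m}$ and $\partial\La_{96m}$. In each case use at most $Cm/r$ sets $\La_r(x)$, with the hexagons $\La_{3m}(x)$. The two upper bounds are independent, and $T^2$ is at most their product. Therefore
\[
t(64m)\le C\frac mr\big(\EE D(\La_r,\La_{3m})+3\big)\le C(r/m)^\kappa t(m)+C\frac mr .
\]
Take $m/r$ equal to a large constant. Then $t(64m)\le t(m)/2+C$, so $t(m)$ is bounded over the powers $m\le L$ of $64$. Conclude by \eqref{eq:D} and Lemma~\ref{lem:pin}(a).
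\end{proof}

\begin{proposition}\label{prop:holes}
There is $c>0$ such that $b^-(m)\ge c$ for all $m\le L$.
\end{proposition}
\begin{proof}
Let $K$ be a large constant, $r\ge2$, $n=Kr<L$ and $\La=\La_{4n}$. Put $x_i=(ir,0)$ for $|i|\le K$. By Proposition~\ref{prop:modes}, all the $D(\La_{4r}(x_i),\La)$ vanish, except with probability $CK^{-\kappa}\le\varepsilon_1/2$.

Suppose that they vanish and that $\La$ contains no hole of diameter at least $r$. Then consecutive hexagons $\La_{4r}(x_i)$ share two pinned vertices, so all their pinned vertices form one locked set. Hence $\cO^+(n,4n)$ occurs. As $\rho^+(n)\le1-\varepsilon_1$, we deduce that $\PP(\cO^-(r,4Kr))\ge\varepsilon_1/2$. Apply Lemma~\ref{lem:PP}.
\end{proof}

We can now prove Theorem~\ref{th:cross}. Recall that $L(p_r)=\infty$, and let $m$ be a small multiple of $n$. Cover the axis of $n\Omega$ that joins $nA$ to $nB$ by the interiors of boundedly many hexagons $\La_m(x)$. If each has a barrier of sign $+$, Lemma~\ref{lem:obj}(a) gives a rigid graph whose outer cycle surrounds the axis and stays within distance $6m$ of it. Then $\cR_n$ occurs.

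Next cover the side $nA$ in the same way. If each hexagon has a barrier of sign $-$, then $\cR_n$ fails, by Lemma~\ref{lem:screen}(b).

Neither construction depends on $\xi$. Both have probability bounded below, by Propositions~\ref{prop:bodies} and~\ref{prop:holes} and the Harris inequality. \qed

\section{Proof of Theorem~\ref{th:power}}

Barriers at the scales $m=6^j$ are independent. By Proposition~\ref{prop:holes} and Lemma~\ref{lem:screen}(b), the origin belongs to a rigid component of diameter at least $n$ with probability at most $C\min(n,L)^{-c}$. By Proposition~\ref{prop:bodies}, $c\le\rho^+(n)\le1-\varepsilon_1$ for $2\le n<L$. The lower bound in (a) follows by a union bound over the vertices of $\La_{4n}$.

Suppose that $L<\infty$. If $p>p_r$, then Lemma~\ref{lem:HP} with $R=\lceil n/2\rceil$ gives $\rho^+(n)\ge1-Ce^{-cn/L}$. If $p<p_r$, cover $\La_{4n}$ by boundedly many hexagons of radius $\lfloor n/20\rfloor$. Lemmas~\ref{lem:HP} and~\ref{lem:screen}(b) give $\rho^+(n)\le Ce^{-cn/L}$.

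To bound $L$, let $u$ lie between $p_r$ and $p$, so that $L(u)\ge L(p)$. Let $n$ be at most a fixed multiple of $L(p)$. Tile the lattice by cells of side $25^j\le\min(n,L(p))/100$, with $j$ maximal, and shift the tiling uniformly at random. Run the algorithm of Lemma~\ref{lem:algo}, with sign $-$ and $\ell=1$, in every cell that meets $\La_{4n}$. By Lemma~\ref{lem:screen}(b) it determines $\cO^+(n,4n)$, and it reads each edge with probability at most $\delta=Cn^{-2\kappa}$.

The inequality of O'Donnell, Saks, Schramm and Servedio \cite{OSSS} states that an increasing event $A$ determined in this way satisfies $\frac d{du}\PP_u(A)\ge\PP_u(A)(1-\PP_u(A))/\delta$. An upper bound comes from \eqref{eq:OS}, applied to the states of single edges, and Russo's formula. Thus
\[
cn^{2\kappa}\rho_u^+(n)(1-\rho_u^+(n))\le\frac{d}{du}\rho_u^+(n)\le Cn^{1-\kappa}.
\]

For $n<L(p)$ the left side is at least $cn^{2\kappa}$. Integrating gives $|p-p_r|\le Cn^{-2\kappa}$. So $L(p)$ is finite and at most $C|p-p_r|^{-1/(2\kappa)}$.

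Now let $n$ be a large fixed multiple of $L(p)$. The exponential bounds above give $|\rho_p^+(n)-\rho^+_{p_r}(n)|\ge c$. Hence $|p-p_r|\ge cn^{\kappa-1}$, that is, $L(p)\ge c|p-p_r|^{-1/(1-\kappa)}$. This proves (b).

For $p>p_r$, Lemma~\ref{lem:HP} and the first paragraph give $cL^{-2}\le\theta(p)\le CL^{-c}$. So (c) follows from (b). \qed

\section{Proof of Theorem~\ref{th:smooth}}

Fix an edge $e$ at the origin. Let $h(n)$ be the probability that its ends form an active pair in $\La_n$ for the configuration $\omega\setminus e$. We claim that, uniformly in $p$,
\begin{equation}\label{eq:h}
h(n)\le Cn^{-1-\kappa}.
\end{equation}
The function $h$ is nonincreasing. For $n\le L$ we have $(1-p)h(n)\le\EE D(\La_1,\La_n)$, and Proposition~\ref{prop:modes} applies. For $n\ge5L$, a pair that is active in $\La_n$ is active in $\La_L$, and there is no $\lfloor n/5\rfloor$-barrier at the origin. These two events are independent. By Lemma~\ref{lem:HP}, $h(n)\le CL^{-1-\kappa}e^{-cn/L}$, which gives \eqref{eq:h}.

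Let $\mathcal L_n$ be the event that the ends of $e$ are locked in $\omega_{\La_n}\setminus e$. Put $u_n(p)=\PP_p(\mathcal L_n)$ and $u=\lim u_n$. By Russo's formula and dominated convergence,
\[
f(p)=2-3\int_0^p(1-u(s))\,ds,\qquad u_n'(p)=\sum_{e'}\PP_p(e'\text{ is pivotal for }\mathcal L_n).
\]

Suppose that $e'$ is pivotal for $\mathcal L_n$, and let $H=\omega_{\La_n}\setminus\{e,e'\}$. Neither $e$ nor $e'$ is locked in $H$, and by the exchange property each is locked once the other is added. So each of them is active, for $H$, in any hexagon that contains it, lies in $\La_n$ and avoids the other. Indeed a motion supported inside such a hexagon satisfies the equation of the other edge, so adding the edge raises $\rk$ but not $\rk^\partial$.

Let $k$ be the distance from $e'$ to $e$, and $j$ its distance to $\partial\La_n$. Using two disjoint hexagons and \eqref{eq:h}, we see that $e'$ is pivotal with probability at most
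\[
Ck^{-1-\kappa}\big(k^{-1-\kappa}+(1+j)^{-1-\kappa}\one_{j<k}\big).
\]
The edges with $k\ge n^{1/4}$ therefore contribute at most $Cn^{-\kappa/2}$ to $u_n'$, and likewise to $u_{2n}'$.

If an edge $e'$ with $k<n^{1/4}$ is pivotal for just one of $\mathcal L_n$ and $\mathcal L_{2n}$, then $\mathcal L_{2n}\setminus\mathcal L_n$ occurs for one of its two states. In this state $e$ is active in $\La_n$. So these edges contribute at most $Cn^{1/2}h(n)$ to $|u_{2n}'-u_n'|$.

Altogether $|u_{2n}'-u_n'|\le Cn^{-c}$, uniformly in $p$. Hence $u$ is continuously differentiable, and $|u'-u_n'|\le Cn^{-c}$ when $n$ is a power of two. Since trivially $|u_n''|\le Cn^4$, we get $|u'(p)-u'(p')|\le Cn^4|p-p'|+Cn^{-c}$. Choose $n$ of order $|p-p'|^{-1/5}$. \qed

\section{Proof of Theorem~\ref{th:univ}}\label{sec:univ}

Let $p=p_r$, and suppose that the joint laws are asymptotically equal for every finite family of triples. We shall find too many joints shared by large rigid components.

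We first note that two rigid graphs containing curves that cross each other transversally share two vertices. Otherwise the curves cross at the only common vertex $v$. By $2$-connectivity, the first graph has a cycle through the two edges of its curve at $v$. This cycle separates two neighbours of $v$ in the second graph, contradicting the $2$-connectivity of that graph.

\emph{Step 1: crossings become local.} Fix a triple whose region $\Omega$ has axis-parallel sides, and a small $\delta>0$. Let $\cR^0$ (respectively $\cR^1$) be the event that $\cR=\cR_n(\Omega,A,B)$ holds after closing (respectively opening) all edges outside the $\delta n$-neighbourhood of $n\Omega$. Then $\cR^0\subseteq\cR\subseteq\cR^1$. We claim that
\begin{equation}\label{eq:local}
\PP(\cR^1\setminus\cR^0)\to0 .
\end{equation}

Along each boundary polygon of $\Omega$, place a ring of thin rectangles, disjoint from $\Omega$ and within distance $\delta/2$ of it, so that consecutive rectangles cross. Let $\mathcal F$ be the event that, after scaling by $n$, they are all crossed lengthwise by rigid components. Each ring then contains a cycle of one rigid component. A motion is trivial on such a cycle, and can be continued by the same trivial motion on the side away from $n\Omega$. So opening edges on that side locks no new set near $n\Omega$, and $\mathcal F\cap\cR^1\subseteq\cR$.

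For Bernoulli percolation, the event corresponding to $\mathcal F$ has probability bounded below and is independent of $\mathcal B_n(\Omega,A,B)$. The Harris inequality and our assumption give
\[
\PP(\mathcal F)\PP(\cR^1)\le\PP(\mathcal F\cap\cR)=\PP(\mathcal F)\PP(\cR)+o(1).
\]
Similarly, let $\mathcal F'$ be the event that no rigid component crosses the collar between distances $\delta n/4$ and $\delta n/2$ from $n\Omega$. It is decreasing, and $\mathcal F'\cap\cR\subseteq\cR^0$. So
\[
\PP(\mathcal F')\PP(\cR^0)\ge\PP(\mathcal F'\cap\cR)=\PP(\mathcal F')\PP(\cR)+o(1).
\]
This proves \eqref{eq:local}.

\emph{Step 2: a four-arm event.} Let $K$ be a large integer and $\Omega_0=\{z:2\le\|z\|_\infty\le K\}$. To the east, define an inner gate, an outer gate and a plug by
\[
[\tfrac54,2]\times[-\tfrac14,\tfrac14],\qquad K\big([1,\tfrac74]\times[-\tfrac14,\tfrac14]\big),\qquad[\tfrac43,\tfrac53]\times[-\tfrac12,\tfrac12].
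\]
Rotate them to the north, west and south. The \emph{tip} of a gate is its side opposite to the one attached to $\Omega_0$. Let $\Omega^+$ be $\Omega_0$ with the east and west gates, and $\Omega^-$ be $\Omega_0$ with the north and south gates. The \emph{left} and \emph{right walls} are the parts of $\partial\Omega^-$, tips excluded, in the left and right half-planes.

Let $\cE_n$ be the event that, after scaling by $n$:
\begin{itemize}
\item in $\Omega^+$ the two east tips are joined, and so are the two west tips; the east and west plugs are crossed between their short sides;
\item in $\Omega^-$ the left wall is not joined to the right wall; the north and south plugs are not crossed between their long sides.
\end{itemize}
Here we use the versions $\cR^0$ in the first item and $\cR^1$ in the second, with $\delta=1/100$.

For Bernoulli percolation these conditions follow from four alternating arms between the tips, together with open or closed crossings of the plugs. By Kesten's arm separation theorem \cite{Kesten}, \cite[Section~4]{Nolin}, prescribing the landing zones and the extensions of four arms costs a factor independent of $K$. By \cite{SW}, the probability of four alternating arms between scales $n$ and $Kn$ is, for $n\to\infty$, of order $K^{-5/4+o(1)}$. Using \eqref{eq:local}, we can fix $K\ge4$ and $n_0$ such that
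\[
\PP(\cE_n)\ge K^{-3/2}\qquad\text{for all }n\ge n_0 .
\]

Put $n_j=K^jn_0$. Take two strips of triangles along the positive and negative horizontal half-axes, of length about $7n_0/4$, which meet the vertical axis only at the origin. Let $\cE_*$ be the event that their edges are open, and that all edges meeting the vertical axis at a point $(0,y)$ with $0<|y|\le7n_0/4$ are closed.

Two of the events $\cE_*,\cE_{n_0},\cE_{n_1},\dots$ share edges only where their gates or strips overlap. There they are both increasing to the east and west, and both decreasing to the north and south. Integrate out the edges that are not shared, and reverse the order on the north and south ones. The Harris inequality shows that $\cE=\cE_*\cap\cE_{n_0}\cap\dots\cap\cE_{n_J}$ satisfies
\begin{equation}\label{eq:many}
\PP(\cE)\ge cK^{-3J/2}.
\end{equation}

\emph{Step 3: counting joints.} On $\cE$, the east strip and the east crossings of index $j<J$ are glued by the plugs into one rigid graph. It contains the origin, has diameter at least $n_J$, and lies in $\{\|z\|_\infty\le2n_J\}$. The same holds to the west. We claim that these graphs are in different rigid components of the configuration restricted to $Q=\{\|z\|_\infty\le Kn_J\}$.

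If not, by $2$-connectivity that component contains a path from $(-1,0)$ to $(1,0)$ that avoids the origin. Let $\Sigma=Q\cap\bigcup_{j\le J}n_j\Omega^-$. A piece of the path runs inside $\Sigma$ from the left half of $Q\setminus\Sigma$ to its right half. This piece crosses the vertical axis at some $|y|>7n_0/4$, and it cannot traverse a north or south plug. So it stays in a single $n_j\Omega^-$, away from the tips, and joins the left wall to the right wall. This contradicts $\cE_{n_j}$.

Let $N$ be the number of rigid components of diameter at least $n_J$ in the configuration restricted to $\{\|z\|_\infty\le3n_J\}$. By \eqref{eq:none} and the BK inequality, $\EE N^2\le C$. If $\|x\|_\infty\le n_J$ and the translate of $\cE$ by $x$ occurs, then $x$ belongs to two of these components. Two components share at most one vertex, so $cn_J^2\,\PP(\cE)\le\EE N^2\le C$. This contradicts \eqref{eq:many} for large $J$. \qed

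\section{Proof of Lemma~\ref{lem:rsw}}\label{sec:rsw}

As in \cite{KST}, we descend to a scale at which paths can be glued, and then return to scale $n$. Let $\Gamma$ be the lattice of translations, normalized to be $\T$. Below, $C$, $C'$ and a small $\eta$ are absolute constants, while $a_1,a_2,\dots$ depend only on $a$.

\emph{Chains.} Suppose that an increasing event $\mathcal G$ provides a connected open set in $B(0,Cm)$. Suppose also that, for some $v\in\Gamma$ with $|v|\ge m/C$, the sets provided by $\mathcal G$ and by its translate by $v$ always intersect. Successive translates then form a long connected set in a tube of width $O(m)$. Three rotated tubes, placed along the sides of a triangle of inradius $5R/4$, give
\begin{equation}\label{eq:chain}
\PP(\mathcal C(R))\ge\PP(\mathcal G)^{C'R/m}\qquad(R\ge C'm).
\end{equation}

\emph{Fat and thin arms.} An \emph{$m$-arm} is an open path from $B(0,m)$, stopped when it first leaves $B(0,100m)$. It is \emph{$l$-fat} if at least $\eta m^2$ points of $\Gamma$ lie within Euclidean distance $l$ of it, and \emph{$l$-thin} otherwise.

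Suppose that $m\ge\max(l,1)$, and that an $l$-fat $m$-arm exists with probability $s$. At least half of the pairs of points near such an arm are at distance $\sqrt\eta\,m/10$ or more. By averaging, there are $x,y\in\Gamma\cap B(0,102m)$ with
\begin{equation}\label{eq:pair}
|x-y|\ge\sqrt\eta\,m/10,\qquad\PP\big(\text{an $m$-arm meets $B(x,l)$ and $B(y,l)$}\big)\ge s\eta^2/C .
\end{equation}

Let $k\le n$ be the least $l\ge0$ for which an $l$-fat $n$-arm exists with probability at least $a/2$. If $k=0$, then \eqref{eq:pair} and \eqref{eq:chain} with $v=y-x$ prove the lemma. So let $k>0$ and $l=k/2$. An $l$-thin $n$-arm exists with probability at least $a/2$. By \eqref{eq:pair} at precision $k$ and translation invariance, $\PP(\mathcal A(m))\ge a_1$ whenever $k\le m\le n/1000$, for some $a_1\le a$.

Let $m\ge1$ be the smallest number of the form $n/1000^i$, $i\ge0$, for which an $l$-thin $m$-arm exists with probability at least $a_1/2$. An $m$-arm has at least $\max(l^2,m)/C$ points of $\Gamma$ within distance $l$. So, for small $\eta$, thinness forces $m'=m/1000\ge\max(k,1)$. By minimality, an $l$-fat $m'$-arm exists with probability at least $a_1/2$.

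Apply \eqref{eq:pair} at scale $m'$, and let $U$ consist of $y-x$ and its rotations by $\pm2\pi/3$. For $w\in\Gamma$ and $u\in U$, call an open path from $B(w,l)$ to $B(w+u,l)$ inside $B(w,m)$ a \emph{link} at $(w,u)$. Each link exists with probability at least $a_2$.

\emph{Gluing at scale $m$.} Take four equilateral triangles made of steps from $U$, with centres in $B(0,m)$ and inradii within $m$ of $10m$, $20m$, $30m$ and $40m$. They have at most $C/\sqrt\eta$ step endpoints in all. Shift them by a uniform point of $\Gamma\cap B(0,m)$. For a given $l$-thin $m$-arm, the expected number of endpoints within distance $l$ of it is at most $C\sqrt\eta\le1/2$. Hence, for some fixed shift, with probability at least $a_1/4$ there is an $m$-arm $\gamma$ that misses the discs of radius $l$ around all the endpoints.

On each triangle there is a step $(w,u)$ such that $\gamma$ separates $w$ from $w+u$ in $B(w,m)$. Otherwise a closed curve in $B(0,100m)$ would wind around $B(0,m)$ and avoid $\gamma$. Every link at such a step meets $\gamma$. Two of the four steps have the same $u$. By the pigeonhole principle, there are fixed steps $(w,u)$ and $(w+v,u)$, with $|v|\ge m$, such that with probability at least $a_3$ some $m$-arm misses their discs and separates both.

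Let $\mathcal G$ be the event that such an arm exists, together with a link at $(w+v,u)$. The link meets this arm, and also the arm provided by the translate of $\mathcal G$ by $v$. So \eqref{eq:chain} applies at scale $m$. If $3C'm>n$, the lemma follows.

\emph{Return to scale $n$.} Suppose that $3C'm\le n$, and take $x,y$ as in \eqref{eq:pair} for scale $n$ and precision $k\le m$. With probability at least $a_4$, an $n$-arm meets $B(x,k)$ and $B(y,k)$, and an open cycle in $B(y,3C'm)$ surrounds $B(y,k)$. This cycle meets the arm, and also the arm provided by the translate of this event by $y-x$. Now \eqref{eq:chain} at scale $n$ completes the proof. \qed

\begin{thebibliography}{99}
\bibitem{AP} M.~Aizenman and R.~Peled, A power-law upper bound on the correlations in the 2D random field Ising model, \emph{Comm. Math. Phys.} 372 (2019).
\bibitem{AW} M.~Aizenman and J.~Wehr, Rounding effects of quenched randomness on first-order phase transitions, \emph{Comm. Math. Phys.} 130 (1990).
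\bibitem{AS} N.~Alon and J.~Spencer, \emph{The Probabilistic Method}, 4th ed., Wiley, 2016.
\bibitem{BLM} J.~Barr\'e, M.~Lelarge and D.~Mitsche, On rigidity, orientability and cores of random graphs with sliders, arXiv:1412.1004.
\bibitem{CCFS} J.~T.~Chayes, L.~Chayes, D.~S.~Fisher and T.~Spencer, Finite-size scaling and correlation lengths for disordered systems, \emph{Phys. Rev. Lett.} 57 (1986).
\bibitem{DX} J.~Ding and J.~Xia, Exponential decay of correlations in the two-dimensional random field Ising model, \emph{Invent. Math.} 224 (2021).
\bibitem{GSS} J.~Graver, B.~Servatius and H.~Servatius, \emph{Combinatorial Rigidity}, AMS, 1993.
\bibitem{Grimmett} G.~Grimmett, \emph{Percolation}, 2nd ed., Springer, 1999.
\bibitem{Hag} O.~H\"aggstr\"om, Uniqueness in two-dimensional rigidity percolation, \emph{Math. Proc. Cambridge Philos. Soc.} 130 (2001).
\bibitem{H98} A.~E.~Holroyd, Existence and uniqueness of infinite components in generic rigidity percolation, \emph{Ann. Appl. Probab.} 8 (1998), 944--973.
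\bibitem{H01} A.~E.~Holroyd, Rigidity percolation and boundary conditions, \emph{Ann. Appl. Probab.} 11 (2001), 1063--1078.
\bibitem{IM} Y.~Imry and S.-K.~Ma, Random-field instability of the ordered state of continuous symmetry, \emph{Phys. Rev. Lett.} 35 (1975).
\bibitem{JT} D.~J.~Jacobs and M.~F.~Thorpe, Generic rigidity percolation: the pebble game, \emph{Phys. Rev. Lett.} 75 (1995), 4051; Generic rigidity percolation in two dimensions, \emph{Phys. Rev. E} 53 (1996), 3682.
\bibitem{JB} N.~Javerzat and M.~Bouzid, Evidences of conformal invariance in 2D rigidity percolation, \emph{Phys. Rev. Lett.} 130 (2023).
\bibitem{KMT} S.~P.~Kasiviswanathan, C.~Moore and L.~Theran, The rigidity transition in random graphs, \emph{Proc. SODA}, 2011.
\bibitem{Kesten} H.~Kesten, Scaling relations for 2D-percolation, \emph{Comm. Math. Phys.} 109 (1987).
\bibitem{KST} L.~K\"ohler-Schindler and V.~Tassion, Crossing probabilities for planar percolation, \emph{Duke Math. J.} 172 (2023).
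\bibitem{Laman} G.~Laman, On graphs and rigidity of plane skeletal structures, \emph{J. Engrg. Math.} 4 (1970).
\bibitem{Lu} M.~Lu, Y.~Song, Q.~Shi, M.~Li and Y.~Deng, High-precision dynamic Monte Carlo study of rigidity percolation, arXiv:2601.21399.
\bibitem{MDL} C.~Moukarzel, P.~M.~Duxbury and P.~L.~Leath, Infinite-cluster geometry in central-force networks, \emph{Phys. Rev. Lett.} 78 (1997).
\bibitem{Nolin} P.~Nolin, Near-critical percolation in two dimensions, \emph{Electron. J. Probab.} 13 (2008).
\bibitem{OSSS} R.~O'Donnell, M.~Saks, O.~Schramm and R.~Servedio, Every decision tree has an influential variable, \emph{Proc. FOCS}, 2005.
\bibitem{OS} R.~O'Donnell and R.~Servedio, Learning monotone decision trees in polynomial time, \emph{SIAM J. Comput.} 37 (2007).
\bibitem{Peled} Y.~Peled, On the $d$-rigidity phase transition in random graphs, arXiv:2605.25711.
\bibitem{SS} O.~Schramm and J.~Steif, Quantitative noise sensitivity and exceptional times for percolation, \emph{Ann. of Math.} 171 (2010).
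\bibitem{SW} S.~Smirnov and W.~Werner, Critical exponents for two-dimensional percolation, \emph{Math. Res. Lett.} 8 (2001).
\end{thebibliography}

\end{document}
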